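\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\def\U{\operatorname{U}\nolimits}
\def\Id{\operatorname{Id}\nolimits}
\def\ad{\operatorname{ad}\nolimits}
\def\grad{\operatorname{grad}\nolimits}
\def\re{\operatorname{Re}\nolimits}
\def\CAT{\operatorname{CAT}\nolimits}
\def\bB{{\mathbf{B}}}
\def\bP{{\mathbf{P}}}
\def\bpi{{\boldsymbol{\pi}}}
\def\A{{\mathcal{A}}}
\def\M{{\mathcal{M}}}
\def\tM{{\widetilde{\mathcal{M}}}}
\def\hM{{\widehat{\mathcal{M}}}}
\def\cH{{\mathcal{H}}}
\def\cL{{\mathcal{L}}}
\def\gt{{\mathfrak{t}}}
\def\CM{{\mathbf{C}}}
\def\RM{{\mathbf{R}}}
\def\ZM{{\mathbf{Z}}}

\title[Springer theory for subgroups of braid groups]
{Springer theory for arbitrary subgroups of complex braid groups}
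\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\flushleft {\bf Abstract} \small
In a complex braid group, the centralizer of a root of the full twist is known
to be the fundamental group of a fixed point set. We extend this to the
centralizer of an arbitrary subgroup: it is always the fundamental group of the
quotient of an aspherical hyperplane complement by a free action of a finite
group. The proof is case-free, and uses the metrics of
Couwenberg-Heckman-Looijenga.
}

\bigskip

{\bf Notations}

Fixed point sets are written $X^G$, centralizers $C_A(G)$ and normalizers
$N_A(G)$. Hermitian forms are linear in the first variable. A {\em reflection
group} of rank $n$ is a finite group $W\subset\U(V)$ generated by complex
reflections, with $\dim V=n$ and $V^W=0$. Its set of reflecting hyperplanes is
$\A$. For a {\em flat} $L$, that is, an intersection of elements of $\A$, we let
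$L^\circ$ be the complement in $L$ of the hyperplanes which do not contain $L$.
The {\em parabolic subgroup} $W_L$ is the pointwise stabilizer of $L$, viewed as
a reflection group on $L^\perp$. We put $\M=V^\circ$. A notation such as
$\M(W')$ refers to the same object for another reflection group $W'$.

\smallskip
{\bf Introduction}

Let $W$ be a reflection group and let $X=\M/W$. The braid group of $W$ is
$\bB=\pi_1(X)$, and its pure braid group is $\bP=\pi_1(\M)$. The group $\mu_d$
of $d$-th roots of unity acts on $X$, and has a fixed point $x$ exactly when $d$
is regular in the sense of Springer \cite{springer}. For irreducible $W$, Bessis,
Digne and Michel \cite{bdm} conjectured that
\begin{equation}\label{bdm}
\pi_1(X^{\mu_d},x)\longrightarrow\pi_1(X,x)^{\mu_d}
\end{equation}
is then an isomorphism. The target is the centralizer of a $d$-th root of the
full twist $\bpi$. They proved this for the symmetric groups, the groups
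$G(p,1,r)$ and nine exceptional groups. Bessis \cite[Theorem 12.4]{bessis}
settled the well-generated case, and Garnier \cite{garnier} the general one.

These results concern periodic braids only. For the symmetric groups,
Gonz\'alez-Meneses and Wiest \cite{gmw} combined \cite{bdm} with
Nielsen-Thurston theory to describe the centralizer of any one braid. Our
purpose is to extend (\ref{bdm}) to the centralizer of any set of braids, for
any reflection group.

Let $\tM$ be the universal cover of $\M$, and let $\Gamma$ be the group of all
lifts to $\tM$ of elements of $N_{\U(V)}(W)$. Thus $\bB$ and $\bP$ are the
preimages in $\Gamma$ of $W$ and of $1$. We call {\em Springer space} of $W$ a
non-empty space $(L^\circ)^F$, where $L$ is a flat of an irreducible parabolic
subgroup $W'$ of $W$, and $F$ is a group of unitary maps which normalize $W'$
and stabilize $L$. It is the complement of a hyperplane arrangement in $L^F$.
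The set of regular $\zeta$-eigenvectors of a regular element is the basic
example.

\begin{theo}\label{main}
Let $W$ be a reflection group of rank $n$. Let $G$ be any subgroup of $\bB$ or,
more generally, any subgroup of $\Gamma$ with finite image in $\U(V)$. Put
$K=G\cap\bP$ and $F=G/K$, and let $W_G$ be the image of $C_\bB(G)$ in $W$.
\begin{itemize}
\item[(i)] There is an aspherical variety
$$\M_G=U_1\times\dots\times U_r\times(\CM^\times)^t$$
of dimension at most $n$, where the $U_j$ are Springer spaces of $W$, and there
is a free action of $W_G$ on $\M_G$, linear on $\prod U_j$ and monomial on the
torus, such that
$$C_\bP(G)\simeq\pi_1(\M_G),\qquad C_\bB(G)\simeq\pi_1(X_G),\qquad
\text{where }X_G=\M_G/W_G.$$
\item[(ii)] The finite group $F$ acts algebraically on $X_K$ with a fixed point
$x$, and induces on $\pi_1(X_K,x)=C_\bB(K)$ the conjugation action of $G$. The
variety $X_G$ is the connected component of $x$ in $X_K^F$, and the natural
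morphism
$$\pi_1(X_K^F,x)\longrightarrow\pi_1(X_K,x)^F=C_\bB(G)$$
is an isomorphism.
\item[(iii)] If $K=1$, then $X_K=X$, with the natural action of $F$.
\end{itemize}
\end{theo}

If $x\in X^{\mu_d}$, the action of $\mu_d$ lifts to an action on $\tM$ fixing a
point above $x$. This gives a group $G\simeq\mu_d$ with $K=1$, for which (ii) is
the isomorphism (\ref{bdm}).

A smooth affine variety of dimension at most $n$ has the homotopy type of a
finite complex of dimension at most $n$, and the cohomology of a hyperplane
complement is known \cite{ot}. Hence:

\begin{coro}
The centralizer in $\bB$ of any subset of $\bB$ has a finite classifying space
of dimension at most $n$. The integral cohomology ring of its intersection with
$\bP$ is an Orlik-Solomon algebra; in particular this ring is torsion-free and
generated in degree one.
\end{coro}

We use neither Garside structures nor the classification of reflection groups.
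In sections 1 to 3 we show that, for irreducible $W$, a complex hyperbolic
metric of \cite{chl} leads to a $\CAT(-1)$ space on which $\Gamma$ acts. This
requires a $\CAT(0)$ property of a family of flat metrics (theorem \ref{cat0}).
For the Euclidean member of the family and real $W$, that property is
conjecture 1.4 of Allcock \cite{allcock}, which is related to a conjecture of
Charney and Davis \cite{cd}; see \cite{pp,pp2} for earlier partial results. We
prove it in full. Section 4 studies the point stabilizers, and section 5 builds
$\M_G$ by induction on the rank.

\section{The local model}

In sections 1 to 3 the group $W$ is irreducible. For $H\in\A$, let $\alpha_H$ be
a linear form of norm $1$ with kernel $H$, and let $e_H$ be the orthogonal
projection onto $H^\perp$. Put $k=n/|\A|$, so that $k\sum e_H=\Id$, and
$$A=k\sum_{H\in\A}\frac{d\alpha_H}{\alpha_H}\,e_H,\qquad \nabla=d-sA
\qquad(s\in\RM).$$
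The {\em Dunkl connection} $\nabla$ on the tangent bundle of $\M$ is flat for
all $s$ \cite[\S2]{chl}. It is torsion-free, since $A_vw$ is symmetric in $v$
and $w$. We write $x$ both for a point of $\M$ and for the radial vector field,
so that $A_xv=v$.

The following result is \cite[Theorem 3.1]{chl}, applied to the flat Hermitian
forms constructed for reflection arrangements in \cite[\S3]{chl}.

\begin{theo}[Couwenberg-Heckman-Looijenga]\label{chl}
Let $n\geq2$. For some $\epsilon>0$ there are $\nabla$-flat Hermitian forms
$h=h_s$ on $\M$, depending smoothly on $s\in[0,1+\epsilon)$, with the following
properties. The form $h_0$ is the given one, and $h_s$ is positive definite for
$s<1$. The form $h_1$ is positive semi-definite with kernel $\CM x$. For $s>1$,
the form $h_s$ has signature $(n-1,1)$ and $h_s(x,x)<0$.
\end{theo}

For $n=1$ and $0\leq s<1$ we put $h_s=|x|^{-2s}h_0$. We always write $a=1-s$.
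The value of $h$ at $\lambda x$ is $|\lambda|^{-2s}$ times its value at $x$. For
$s\neq1$ put
$$E=x/a,\qquad \Phi=h(E,E).$$
Then $\nabla E=\Id$. So, for a constant vector $v$,
\begin{equation}\label{pot}
\partial_v\Phi=h(v,E),\qquad \partial_v\bar\partial_v\Phi=h(v,v),\qquad
\partial_v^2\Phi=-s\,h(A_vv,E).
\end{equation}
For $s<1$, the flat metric $g_s=\re h_s$ makes $\M$ a Riemannian cone with
radius $\Phi^{1/2}$.

Assume $n\geq2$, and let $p\in L^\circ$ for a flat $L\neq0$. Decompose $W_L$
into irreducible groups $W_i\subset\U(V_i)$, so that
$V=L\oplus\bigoplus V_i$. Let $A^p$ be the part of the sum $A$ where
$H\supset L$. The operator $R=k\sum_{H\supset L}e_H$ is zero on $L$ and is a
scalar $\kappa_i>0$ on $V_i$. We have $\kappa_i<1$: otherwise every root would
lie in $V_i$ or in $V_i^\perp$. In particular $k<1$. We decrease $\epsilon$ so
that $s\kappa_i<1$ in all cases. The connection $D=d-sA^p$ is the product of the
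trivial connection on $L$ and of the Dunkl connections of the $W_i$ with
parameters $s\kappa_i$. Let $h^i$ and $E^i$ be the corresponding forms and
vector fields.

The next lemma is essentially in \cite{chl}. We give a proof because we need the
dependence on $s$.

\begin{lemma}\label{local}
There is a holomorphic chart $(V,0)\to(V,p)$, tangent to the identity and smooth
in $s$, which preserves the hyperplanes containing $L$ and carries $D$ to
$\nabla$. In this chart, with $\ell$ the coordinate in $L$,
$$x=p+a\Bigl(\ell+\sum E^i\Bigr),\qquad h=h^L\oplus\bigoplus c_ih^i,$$
where the constant form $h^L$ and the real numbers $c_i$ are smooth in $s$.
Moreover, for $s\neq1$, the form $h_s$ is invariant under $N_{\U(V)}(W)$.
\end{lemma}

\begin{proof}
Put $y=x-p$. Let $\iota$ and $\cL$ be the contraction and the Lie derivative
along the vector field $y$, and grade forms by the eigenvalues of $\cL$. The
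form $A'=A-A^p$ is holomorphic at $y=0$, and $\iota A^p=R$. For integers
$j\geq1$, the operators $j-sR$ and $j-s\ad R$ are invertible. So the equation
$$\cL J=s[R,J]+s(\iota A')J,\qquad J(0)=\Id,$$
has a unique power series solution. It converges by the usual majorant argument,
and is analytic in $s$. The form $\Theta=dJ-sAJ+sJA^p$ satisfies
$\iota\Theta=0$ and, by flatness, $d\Theta=sA\wedge\Theta+s\Theta\wedge A^p$.
Hence $\cL\Theta=s[R,\Theta]+s(\iota A')\Theta$. Since $\Theta$ has only terms
of degree $\geq1$, it vanishes. Thus $J$ conjugates $D$ to $\nabla$.

As $\nabla$ is torsion-free, $J^{-1}dy=dy+\sum_{j\geq2}\beta_j$ is $D$-closed.
From $D\iota+\iota D=\cL-sR$ we get $J^{-1}dy=dy+Df$, where
$f=\sum(j-sR)^{-1}\iota\beta_j$ vanishes to order two. We now use Moser's
method. Put $\vartheta_t=dy+tDf$ and $\xi_t=-\vartheta_t^{-1}(f)$ for
$0\leq t\leq1$. Take residues along $H\supset L$ in $Df$ and in
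$D\vartheta_t=0$. This shows that, at the points of $H$, we have $f\in H$ and
$\vartheta_t(H)=H$. So $\xi_t$ is tangent to $H$. If $Z$ is a $D$-flat frame,
the form $Z^{-1}\vartheta_t$ is closed, and its $t$-derivative $d(Z^{-1}f)$ is
opposite to its Lie derivative along $\xi_t$. The time one flow of $\xi_t$
therefore pulls back the $\nabla$-flat coframe $Z^{-1}J^{-1}dy$ to the $D$-flat
coframe $Z^{-1}dy$. This flow is our chart.

The two sides of the formula for $x$ differ by a holomorphic $D$-flat field
vanishing at $0$. Its lowest term is killed by some $j-sR$, so it is zero.

The statements on $h$ are clear for $s=0$. Let $s>0$. A flat endomorphism of the
tangent bundle of $\M$ commutes with the monodromy around $H$, so it is constant
in the chart at a point of $H^\circ$. It thus extends holomorphically to $V$.
Being homogeneous of degree $0$ it is constant; then it commutes with all $e_H$
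and is scalar. So for $s\neq1$ every flat Hermitian form is a multiple of $h_s$.
The invariance follows, since $N_{\U(V)}(W)$ is compact and $h_s(x,x)$ has
constant sign. Finally, the holonomy of $D$ along an orbit of the unit scalars
of $V_i$ is $\exp(2\pi\sqrt{-1}\,s\kappa_i)\neq1$ on $V_i$, and is trivial on
the other summands. So $h$ is block diagonal, and the uniqueness just proved,
applied to $W_i$, identifies the blocks.
\end{proof}

\begin{lemma}\label{positive}
After decreasing $\epsilon$, the function $a\Phi$ extends to a continuous
positive function on $[0,1+\epsilon)\times(V-\{0\})$.
\end{lemma}

\begin{proof}
For $s=1$ we have $h(\cdot,x)=0$, hence $h^L(\cdot,p)=0$ in lemma \ref{local}.
The formulas of that lemma then show that $a\Phi=h(x,x)/a$ extends continuously,
and is positive for $s<1$. At $s=1$ it is constant, since
$\partial(a\Phi)=h(\cdot,x)$. Suppose this constant is zero. Then $\Phi$ is
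smooth at $s=1$ on $\M$, and $\Phi_1\not\equiv0$ because
$\partial\bar\partial\Phi_1=h_1$. This is impossible, since $\Phi_s(x)$ changes
sign at $s=1$ for every $x$. We conclude by compactness of the unit sphere.
\end{proof}

\section{A contracting flow}

In this section $0\leq s<1$. We show that the unit sphere of $g_s$ shrinks when
$s$ increases. The key is the following inequality.

\begin{prop}\label{key}
For $x\in\M$ and $v\in V$ we have $|h(A_vv,x)|\leq h(v,v)$.
\end{prop}

This is clear for $n=1$. Let $n\geq2$. By continuity we may assume that $s>0$,
that $v\in\M$, and that $x$ and $v$ span a plane which meets the flats of
codimension two only at $0$. For $t\in\CM$, let $u(t)$ be the value of $h(v,v)$
at the point $x+tv$. It is smooth outside finitely many points $t_j$, near which
$u=O(|t-t_j|^{-2sk})$ by lemma \ref{local}.

\begin{lemma}\label{hodge}
If $c$ is not one of the $t_j$, then
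$$\lim_{\rho\to\infty}\int_{|t|>1/\rho}\frac{u(c+t)-u(c)}{|t|^{2+2a}}\,d^2t
\leq0.$$
\end{lemma}

\begin{proof}
We use the Hodge-theoretic computation of a signature, as in \cite{dm}. Put
$y=x+cv$. Restrict the flat unitary bundle $(V,\nabla,h)$ to the line
$\tau\mapsto v+\tau y$, punctured at the hyperplanes. For $V$-valued $1$-forms
put
$$q(\beta)=\frac i2\int h(\beta\wedge\beta)
=\|\beta^{1,0}\|^2-\|\beta^{0,1}\|^2.$$
Near infinity, $\nabla$ has a flat frame of the form $\tau^s$ times an
invertible holomorphic function of $1/\tau$. Integrating term by term, we get
$v\,d\tau=\nabla f$ there, with $f=\tau\varphi(1/\tau)$, $\varphi$ holomorphic
and $\varphi(0)=v/a$. Let $\chi$ be a cut-off function supported near infinity
and equal to $1$ for large $|\tau|$. The form $\beta=v\,d\tau-\nabla(\chi f)$ is
closed, has bounded support, and is square integrable since $sk<1$.

Let $m(\rho)$ be the mean of $h(f,f)$ on $|\tau|=\rho$. For large $\rho$,
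Stokes' formula gives
$$q(\beta)=\int_{|\tau|<\rho}h(v,v)\,d^2\tau-\frac\pi2\rho\,m'(\rho).$$
Now $h(f,f)$ is $|\tau|^{2a}$ times a smooth function of $1/\tau$ with value
$u(c)/a^2$ at $0$. So
$$\frac\pi2\rho\,m'(\rho)=\frac\pi a\rho^{2a}u(c)+O(\rho^{2a-2})
=\int_{|\tau|<\rho}|\tau|^{-2s}u(c)\,d^2\tau+o(1).$$
On our line $h(v,v)=|\tau|^{-2s}u(c+1/\tau)$. Putting $t=1/\tau$, we see that
the limit in the statement is $q(\beta)$.

Subtract from $\beta$ its orthogonal projection on the $L^2$-closure of the
forms $\nabla\psi$, with $\psi$ compactly supported in the punctured line. By
Stokes' formula this does not change $q$. The new form is closed and coclosed,
so its $(1,0)$ part is $w(\tau)d\tau$ with $w$ holomorphic. By lemma
\ref{local}, on our line $h$ is bounded below by a positive multiple of
$(1+|\tau|)^{-2s}h_0$. Hence $\int|w|^2(1+|\tau|)^{-2s}d^2\tau<\infty$. So $w$
is entire, and it vanishes since $s<1$. Thus $q(\beta)\leq0$.
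\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
We use standard facts on the fractional Laplacian $(-\Delta)^a$ of the plane
(see \cite[Chapter I]{landkof}). Its fundamental solution is a positive multiple
of $|t|^{-2s}$. Lemma \ref{hodge} says that $(-\Delta)^au\geq0$ away from the
$t_j$. Let $\psi$ be a test function, and let $\chi_\delta$ be a cut-off at
scale $\delta$ around $t_j$. Then
$$(-\Delta)^a(\chi_\delta\psi)=O\bigl(\delta^2(\delta+|t-t_j|)^{-2-2a}\bigr).$$
The integral of this function against $u$ is $O(\delta^{2s(1-k)})$, which tends
to $0$. So the distribution $(-\Delta)^au$ is a positive measure.

The Kelvin transform $|t|^{-2s}u(1/t)$ is the value of $h(v,v)$ at $v+tx$, and
is smooth at $0$. So $(-\Delta)^au=O(|t|^{-2-2a})$ at infinity. As $u$ tends to
$0$ at infinity, Liouville's theorem for $(-\Delta)^a$ gives
$$u(t)=\int|t-c|^{-2s}\,d\nu(c),$$
where $\nu$ is a positive multiple of $(-\Delta)^au$.

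Write $\Phi(t)$ for $\Phi(x+tv)$. By (\ref{pot}) we have
$|\partial_t\Phi|^2\leq\Phi u$. So $\partial_t\Phi$ is $o(|t-t_j|^{-1})$ at
$t_j$ and $o(|t|)$ at infinity, and $\bar\partial_t\partial_t\Phi=u$ as
distributions. The function
$$\frac1a\int\overline{(t-c)}\,|t-c|^{-2s}\,d\nu(c)$$
also has $\bar\partial_t$-derivative $u$, and is also $o(|t|)$. It therefore
differs from $\partial_t\Phi$ by a constant. Differentiating,
$$|\partial_t^2\Phi|=\frac sa\,
\Bigl|\int\frac{\overline{t-c}}{t-c}\,|t-c|^{-2s}\,d\nu(c)\Bigr|
\leq\frac sa\,u(t).$$
At $t=0$ this is the required inequality, by (\ref{pot}).
\end{proof}

We denote derivatives with respect to $s$ by a dot. Consider the real vector
field
$$\eta_s=-\frac14\grad_{g_s}\dot\Phi-\frac1{2a}E.$$
It is invariant under $W$ and under unit scalars. Differentiating the relation
$d\Phi(x)=2a\Phi$ gives $d\dot\Phi(E)=2\dot\Phi-2\Phi/a$. As $\grad\Phi=2E$, we
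get $\dot\Phi+d\Phi(\eta)=0$. So $\Phi$ is constant along the trajectories of
$\eta$.

By (\ref{pot}), $\partial_v^2\Phi+s\,\partial\Phi(A_vv)=0$. Differentiating in
$s$, we find that the $(2,0)$ part of the $\nabla$-Hessian of $\dot\Phi$ is
$-h(A_vv,E)$. Its $(1,1)$ part is $\dot h$. Hence
\begin{equation}\label{strain}
(\dot g+\cL_\eta g)(v,v)=\frac1a\bigl(\re h(A_vv,x)-h(v,v)\bigr).
\end{equation}
By proposition \ref{key}, this lies between $-\frac2a\,g(v,v)$ and $0$.

Let $S_s=\{x\in\M\mid\Phi_s(x)=1\}$.

\begin{prop}\label{flow}
\begin{itemize}
\item[(i)] The completion of $(\M,g_s)$ is $V$ with its usual topology. Its
distance $d_s$ is continuous on $[0,1)\times V\times V$.
\item[(ii)] The flow of $\eta$ gives diffeomorphisms $S_0\to S_s$. The metrics
$\gamma_s$ on $S_0$ obtained by pulling back $g_s$ satisfy
\begin{equation}\label{lip}
\Bigl(\frac{1-s'}{1-s}\Bigr)^2\gamma_s\leq\gamma_{s'}\leq\gamma_s
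\qquad(s\leq s').
\end{equation}
\item[(iii)] For $s>0$, no minimizing segment of $(V,d_s)$ has $0$ as an
interior point.
\end{itemize}
\end{prop}

\begin{proof}
The case $n=1$ is clear, and we use induction on $n$.

(i) By lemma \ref{local} and induction, the statement holds near any $p\neq0$,
for pairs of points close to $p$. By lemma \ref{positive} the completion is then
$V$, and $d_s(0,\cdot)=\Phi^{1/2}$ is continuous. Let $s_j\to s$. Cutting a
$d_s$-segment into short pieces gives $\limsup d_{s_j}\leq d_s$. For the other
inequality, take $d_{s_j}$-segments. If they approach $0$, use the continuity of
$\Phi$. Otherwise they stay in a compact subset of $V-\{0\}$; cut them into a
bounded number of short pieces and pass to a subsequence.

(ii) Inequality (\ref{lip}) follows from (\ref{strain}) once the flow is known
to exist. Observe first that, for $s>0$, a minimizing segment between two points
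of $\M$ which avoids $0$ lies in $\M$. Indeed, consider the chart at its first
point outside $\M$. Its component in a factor $V_i$ would be a non-constant
segment through $0$, contrary to (iii) for $W_i$.

Suppose that a trajectory $x(s)$ with $\Phi=1$ ceases to exist, forwards or
backwards, at some $s^*\in[0,1)$. It then accumulates on the hyperplane of some
reflection $w\in W$. By (i), the function
$\delta(s)=\min\{1,d_s(x(s),wx(s))\}$ is continuous and positive, and has lower
limit $0$ at $s^*$. When $s>0$ and $\delta(s)<1$, a minimizing segment from
$x(s)$ to $wx(s)$ avoids $0$, so it lies in $\M$. We can move it by the flow for
a short time in both directions. By (\ref{strain}),
$\delta(s')\leq e^{C|s'-s|}\delta(s)$ for $s'$ near $s$, with $C$ uniform near
$s^*$. So $\log\delta$ is Lipschitz near $s^*$, a contradiction.

(iii) By (ii), the flow extends to a $1$-Lipschitz map from the round sphere
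onto the completion of $S_s$, and this map commutes with unit scalars. The
images of two non-antipodal points are at distance $<\pi$. The images of two
antipodal points are joined by a half circle of length $\pi a<\pi$. So all
angles at the vertex are $<\pi$.
\end{proof}

\begin{lemma}\label{collapse}
When $s\to1$, the metric $\gamma_s$ tends to $0$ at almost every point of $S_0$.
\end{lemma}

\begin{proof}
We may assume $n\geq2$. Let $b_s(x)\in[0,1]$ be the norm of the quadratic form
$h(A_vv,x)$ on the $h$-orthogonal space $x^\perp$. The tangent space of $S_s$ is
$\RM ix\oplus x^\perp$, and $h(A_xv,x)=h(v,x)$. So on $S_s$ the form
(\ref{strain}) is at most $-\frac1a(1-b_s)g$, and its trace is the constant
$-2n/a$. In particular the flow preserves the normalized volumes $m_s$ of the
$S_s$.

Project $m_s$ radially to $S_0$. Taking the trace of $\nabla$ shows that
$\det h$ is a constant times $\prod|\alpha_H|^{-2sk}$. So the density of $m_s$
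is proportional to $(a\Phi)^{-n}\prod|\alpha_H|^{-2sk}$. By lemma
\ref{positive}, it is at most $C\prod|\alpha_H|^{-2k}$, with $C$ independent of
$s$. This function is integrable: near $p$ it is comparable to the volume
density of the product of $L$ and the cones $(V_i,g_{\kappa_i})$, whose unit
spheres have finite volume by (\ref{lip}).

Fix $x$. The linear form $\theta_s=h_s(\cdot,x)/a$ has a limit $\theta_1$, and
$\theta_1(x)>0$ by lemma \ref{positive}. So $x^\perp=\ker\theta_s$ tends to a
space on which $h_1$ is definite, while $h(A_vv,x)=a\theta_s(A_vv)$ tends to
$0$. Thus $b_s\to0$ pointwise, and $\int b_s\,dm_s\to0$ by dominated
convergence.

Let $Z\subset S_0$ be the set of starting points of the trajectories $x(s)$ with
$$\int_0^1\frac{1-b_s(x(s))}{1-s}\,ds\leq N,$$
for a given $N$. The integral of $1-b_s(x(s))$ over $Z$ tends to $m_0(Z)$. As
$\int_0^1ds/(1-s)$ diverges, Fubini's theorem gives $m_0(Z)=0$. So the above
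integral is infinite for almost every trajectory, and the lemma follows.
\end{proof}

\section{The completed universal cover}

Let $\hM$ be the completion of $\tM$ for the Euclidean metric; this makes sense
for reducible $W$ too, and is compatible with products. It is a cone with vertex
$0$, and it maps to $V$. Let $U$ be a small ball around $p\in L^\circ$.
Orthogonal projection gives a map $\M\to\M(W_L)$, whose restriction to
$U\cap\M$ is a homotopy equivalence. So each component of the preimage of
$U\cap\M$ in $\tM$ is a universal cover of $U\cap\M$. Hence each point $\hat p$
above $p$ has a {\em standard neighbourhood}, identified with a ball around the
vertex of $L\times\hM(W_L)$.

By lemma \ref{local} and induction, the completion of $\tM$ for $g_s$ has the
same local description. It is therefore the same topological space $\hM$.

We refer to \cite{bh} for $\CAT(\kappa)$ spaces. Call a loop {\em shrinkable} if
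it is null-homotopic through loops whose lengths are bounded by a constant
$<2\pi$. The following lemma is due to Bowditch \cite{bowditch} in the locally
compact case, and to Alexander, Kapovitch and Petrunin in general.

\begin{lemma}\label{shrink}
Let $Y$ be a complete length space which is locally $\CAT(1)$.
\begin{itemize}
\item[(i)] If all loops of length $<2\pi$ are shrinkable, then $Y$ is $\CAT(1)$.
\item[(ii)] A shrinkable loop of length $l$ is null-homotopic through loops of
length $\leq l$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the generalized Hadamard-Cartan theorem of \cite{akp}. Part (ii) is
a step of its proof, which we recall. By the lifting globalization theorem of
\cite{akp}, for $y\in Y$ there is a local isometry from a pointed $\CAT(1)$
space to $(Y,y)$, through which all paths of length $<\pi/2$ from $y$ lift. A
loop is {\em majorized} if it is the boundary value of a $1$-Lipschitz map from
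a convex spherical domain of the same perimeter. If this perimeter is at most
$2\pi-4\delta$, the domain lies within $\pi/2-\delta$ of one of its points. So
any uniformly close loop of length $<2\pi$ lifts to a $\CAT(1)$ space, and is
majorized by Reshetnyak's theorem. Along a homotopy the required closeness is
uniform, by compactness. So a shrinkable loop is majorized, and contracting the
convex domain gives (ii).
\end{proof}

\begin{theo}\label{cat0}
For $0\leq s<1$, the space $(\hM,g_s)$ is $\CAT(0)$.
\end{theo}

\begin{proof}
Let $\widetilde S$ be the universal cover of $S_0$. By (\ref{lip}), its
completion $Y$ for $\gamma_s$ does not depend on $s$. The space $(\hM,g_s)$ is
the Euclidean cone over $(Y,\gamma_s)$. By Berestovskii's theorem
\cite[II.3.14]{bh}, we must show that $(Y,\gamma_s)$ is $\CAT(1)$. For $n=1$ it
is a line. For $n\geq2$, lemma \ref{local} and induction show that the cone is
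locally $\CAT(0)$ away from $0$. So $(Y,\gamma_s)$ is locally $\CAT(1)$ for all
$s$. Fix $s_0$ and a loop $c$ of $\gamma_{s_0}$-length $<2\pi$. By lemma
\ref{shrink} (i), it is enough to show that $c$ is shrinkable for
$\gamma_{s_0}$.

Call a piecewise smooth path in $\widetilde S$ {\em good} if its
$\gamma_s$-length tends to $0$ when $s\to1$. In a coordinate ball, the broken
line joining two given points through a third point $z$ is good for almost every
$z$. This follows from lemma \ref{collapse}, Fubini's theorem and dominated
convergence. Cut $c$ into arcs contained in small $\CAT(1)$ balls, move their
endpoints slightly into $\widetilde S$, and replace them by good paths of almost
minimal length. In such a ball a path can be deformed to a geodesic without
increasing its length. So we may assume that $c$ is a good loop in
$\widetilde S$, of $\gamma_{s_0}$-length $l<2\pi$.

The loop $c$ bounds a disc in $\widetilde S$. Triangulate this disc finely, and
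perturb it so that all edges are good. Contract $c$ across the triangles, one at
a time. Each intermediate loop consists of one of finitely many edge paths and
of an arc of $\gamma_{s_0}$-length at most $1$. Since $\gamma_s$ decreases, $c$
is shrinkable for $\gamma_s$ when $s$ is close to $1$.

Suppose that $c$ is shrinkable for $\gamma_{s'}$, with $s'>s_0$. Its
$\gamma_{s'}$-length is at most $l$. By lemma \ref{shrink} (ii), it contracts
through loops of $\gamma_{s'}$-length at most $l$. By (\ref{lip}), it is then
shrinkable for all $s\leq s'$ with $(1-s)/(1-s')<2\pi/l$. Finitely many such
steps bring us to $s_0$.
\end{proof}

The group $\CM$ acts on $\hM$ by lifting the multiplications by $e^z$. This
action commutes with $\Gamma$, and $2\pi i$ acts as $\bpi$. We call the elements
of $i\RM$ {\em rotations}. Put
$$\cH=(\hM-\{0\})/\CM.$$
The map $\hM-\{0\}\to\cH$ is a principal $\CM$-bundle: where $\alpha_H\neq0$,
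it is trivialized by $\log\alpha_H$. For $n=1$, the space $\cH$ is a point.

\begin{theo}\label{hyp}
The space $\cH$ has a complete $\Gamma$-invariant $\CAT(-1)$ metric.
\end{theo}

\begin{proof}
Let $n\geq2$, and fix $s\in(1,1+\epsilon)$. The restriction of $-h/\Phi$ to
$x^\perp$ defines an invariant metric on $\M/\CM^\times$. It is locally the
metric of complex hyperbolic space, with curvature in $[-4,-1]$.

In the chart at $p$ we have $h^L(p,p)<0$, by lemma \ref{positive}. So $h$ is
positive definite on the orthogonal complement of $p$. Translate the coordinate
$\ell$ by $p/a$. Then $\hM$ is locally a product $\CM\times C$, where the form
is $-|z_0|^2$ on $\CM$, the cone $C$ is the product of a Hermitian space and of
the $\hM(W_i)$, and $E$ is the Euler field of the product. After rescaling $h$,
our point is $o=(1,0)$. By theorem \ref{cat0}, $C$ is $\CAT(0)$. So the
completion of $\tM/\CM$ is locally bi-Lipschitz to $C$, and it is $\cH$. Let $d$
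be its length metric. Loops in $\cH$ can be pushed into the simply connected
subset $\tM/\CM$. By the Cartan-Hadamard theorem \cite[II.4.1]{bh}, it remains
to show that $d$ is $\CAT(-1)$ near the image of $o$.

For $z,z'\in C$ put $\langle z,z'\rangle=|z||z'|\cos\angle(z,z')$. The points
$z$ and $z'$ lie in a flat sector, or on a line through the vertex. So
$\lambda z+\mu z'$ is defined for $\lambda,\mu\geq0$. The $\CAT(0)$ inequality
reads
$$\langle z'',\lambda z+\mu z'\rangle\geq
\lambda\langle z'',z\rangle+\mu\langle z'',z'\rangle.$$
For $u=(z_0,z)$ and $u'=(z_0',z')$ put
$[u,u']=\re z_0\bar z_0'-\langle z,z'\rangle$. Let $r_\theta$ be the flow of
$iE$; it preserves this pairing. For $u,u'$ near $o$ with $[u,u]=[u',u']=1$,
define
$$\cosh\delta(u,u')=\max_{|\theta|\leq1}\,[u,r_\theta u'].$$
The maximum is attained only for small $\theta$, so it depends only on the
images of $u$ and $u'$ in $\cH$. Taking $z_0$ and $z_0'$ real, we see that it is
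$>1$ if these images differ. It is $1$ if they agree, because
$\angle(z,r_\theta z)\leq|\theta|$ gives $[u,r_\theta u]\leq\cos\theta$.

Let $l=\delta(u,u')>0$, and choose the representatives so that
$[u,u']=\cosh l$. For $0\leq t\leq l$ put
$$u_t=\lambda u+\mu u',\qquad \lambda=\frac{\sinh(l-t)}{\sinh l},\qquad
\mu=\frac{\sinh t}{\sinh l}.$$
Then $[u_t,u_{t'}]=\cosh(t-t')$. By the $\CAT(0)$ inequality, every $w$
satisfies
\begin{equation}\label{comp}
\cosh\delta(w,u_t)\leq\lambda\cosh\delta(w,u)+\mu\cosh\delta(w,u').
\end{equation}
Applying this twice gives $\delta(u_t,u_{t'})=|t-t'|$. If we had
$l>\delta(w,u)+\delta(w,u')$, we could choose $t>\delta(w,u)$ with
$l-t>\delta(w,u')$, and the right side of (\ref{comp}) would be $<1$. So
$\delta$ is a geodesic metric on a small ball around $o$. Inequality
(\ref{comp}) is exactly the $\CAT(-1)$ comparison for it.

Finally we compare $\delta$ and $d$. Both $\delta(o,u)$ and $d(o,u)$ are equal
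to $\operatorname{arcsinh}|z|$. Let $u_1=(z_0,z)$ be any point near $o$ with
$[u_1,u_1]=1$. Lemma \ref{local}, applied to the $W_i$, identifies $C$ near $z$
with an open subset of a product of cones $\CM^m\times C'$. This identification
respects the Euler fields, and $z\in\CM^m\times\{0\}$. An element of $\U(m,1)$
then moves $u_1$ to $(1,0)$, and preserves the pairing, the flow $r_\theta$ and
the Riemannian metric. Hence $\delta(u_1,u)=d(u_1,u)$ for all $u$ close enough
to $u_1$. So $\delta$ and $d$ give the same length to every path, and they
coincide near $o$.
\end{proof}

\section{Parabolic subgroups and their strata}

We now allow $W$ to be reducible, except in the statements which involve $\cH$.

\begin{defi}
A {\em parabolic subgroup} of $\bP$ is the stabilizer $\bP_{\hat p}$ of a point
$\hat p\in\hM$. The {\em stratum} $\Sigma(Q)$ of a parabolic subgroup $Q$ is the
set of points with stabilizer $Q$.
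\end{defi}

If $\hat p$ lies above $L^\circ$, then $\bP_{\hat p}\simeq\bP(W_L)$, and the
parabolic subgroups of this group are the stabilizers of the points of a
standard neighbourhood of $\hat p$. The group $Q=\bP_{\hat p}$ determines its
flat $L$: a hyperplane contains $L$ if and only if some element of $Q$ has
non-zero winding number around it. The stabilizer is locally constant on the
preimage of $L^\circ$, so $\Sigma(Q)\to L^\circ$ is a covering.

We need the classification of groups of isometries of a complete $\CAT(-1)$
space, which holds without local compactness (see \cite[Chapters 4 and 6]{dsu}).
An isometry whose displacement has positive infimum is {\em hyperbolic}: it
translates a unique axis. A group without hyperbolic elements has bounded
orbits, and hence a fixed point, or else fixes a point at infinity.

\begin{lemma}\label{dyn}
The orbits of $\bP$ in $\cH$ are discrete. There is $\delta>0$ such that the
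elements of $\bP$ which move a given point by less than $\delta$ have a common
fixed point. If $g\in\bP$ is not hyperbolic, then $\cH^g\neq\emptyset$, and
there is a unique $g'\in g\langle\bpi\rangle$ which fixes the preimage of
$\cH^g$ in $\hM$ pointwise.
\end{lemma}

\begin{proof}
Each point of the compact space $\cH/\bP=(V-\{0\})/\CM^\times$ has a
neighbourhood such that each component of its preimage contains exactly one
point of the fibre. This gives the first assertion. For the second, take for
$\delta$ a Lebesgue number of this cover: the elements in question preserve one
such component. In particular a non-hyperbolic $g$ has a fixed point. On the
fibre above a fixed point, $g$ acts as a power of $\bpi$. The exponent is
constant, because $\cH^g$ is convex.
\end{proof}

The following proposition is known: see \cite{cggw} for real groups, and
\cite{gmm,garnier2} in general. Theorem \ref{hyp} gives a short proof of the
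form that we need.

\begin{prop}\label{inter}
For $\hat p,\hat q\in\hM$, the group $\bP_{\hat p}\cap\bP_{\hat q}$ is a
parabolic subgroup of $\bP_{\hat q}$.
\end{prop}

\begin{proof}
We use induction on the rank. We may assume that $W$ is irreducible and that
$\hat p,\hat q\neq0$. Lift the geodesic between their images in $\cH$ to a path
from $\hat p$ to $\hat q$. By lemma \ref{dyn}, this path is fixed pointwise by
$\bP_{\hat p}\cap\bP_{\hat q}$. Choose on it points
$\hat p=p_0,\dots,p_m=\hat q$ such that, of any two consecutive ones, one lies
in a standard neighbourhood of the other. Put
$Q_j=\bP_{p_0}\cap\dots\cap\bP_{p_j}$, so that
$Q_m=\bP_{\hat p}\cap\bP_{\hat q}$.

Suppose that $Q_j$ is parabolic in $\bP_{p_j}$. If $p_j$ lies in a standard
neighbourhood of $p_{j+1}$, then $Q_{j+1}=Q_j$ is parabolic in $\bP_{p_{j+1}}$.
In the other case, $Q_j$ and $\bP_{p_{j+1}}$ are both parabolic in $\bP_{p_j}$,
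which has smaller rank. So their intersection $Q_{j+1}$ is again parabolic in
$\bP_{p_{j+1}}$.
\end{proof}

In particular, a strict inclusion of parabolic subgroups gives a strict reverse
inclusion of flats. So chains of parabolic subgroups have length at most $n$,
and any intersection of parabolic subgroups is parabolic.

\begin{lemma}\label{ell}
A subgroup $K\subset\bP$ without hyperbolic elements fixes a point of $\cH$.
\end{lemma}

\begin{proof}
We may assume that $K$ fixes a point $\xi$ at infinity. Each $g\in K$ fixes a
point of $\cH$, hence a ray towards $\xi$. As $\cH$ is $\CAT(-1)$, the
displacement of $g$ tends to $0$ along every ray towards $\xi$. By lemma
\ref{dyn}, each finite subset $I\subset K$ has a common fixed point. So the
smallest parabolic subgroup $Q_I$ containing the $g'$, for $g\in I$, is proper.
A maximal $Q_I$ contains $g'$ for all $g\in K$. The image in $\cH$ of its
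stratum is fixed by $K$.
\end{proof}

The next proposition is Springer theory for a stratum. We pass from a completion
to its open part by a local argument, an idea used in \cite[\S6]{allcock}.

\begin{prop}\label{strata}
Let $Q$ be a parabolic subgroup of $\bP$. Let $F\subset N_\Gamma(Q)$ be a
subgroup which acts on $\Sigma=\Sigma(Q)$ through a finite group. Then
$\Sigma^F$ is contractible, and in particular non-empty.
\end{prop}

\begin{proof}
We use induction on the rank. If $W$ is reducible, $\Sigma$ is a product of
strata $\Sigma_i$ which $F$ permutes. Then $\Sigma^F$ is the product, over
representatives of the orbits, of the sets $\Sigma_i^{F_i}$, where $F_i$ is the
stabilizer of $i$. So we may assume that $W$ is irreducible. We may also assume
$Q\neq\bP$, since $\Sigma(\bP)=\{0\}$.

By lemma \ref{dyn}, the set $Z=(\hM-\{0\})^Q$ is the preimage of the non-empty
closed convex set $\cH^Q$. By proposition \ref{inter}, $Q$ is parabolic in
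$\bP_{\hat p}$ for all $\hat p\in Z$. So $\Sigma$ is dense in $Z$, and $F$ acts
on $Z$ through a finite group. Its fixed set in $\cH^Q$ is thus non-empty and
convex. On a fibre $\CM$ above this set, $F$ acts by a finite group of
translations, hence trivially. So $Z^F$ is a principal $\CM$-bundle over a
contractible space, and is contractible.

Let $\hat p\in Z^F$ lie above $L^\circ$. In a standard neighbourhood, $F$ acts
linearly on $L$, and acts on $\hM(W_L)$ through $\Gamma(W_L)$. There $\Sigma$
becomes $L\times\Sigma'$, where $\Sigma'$ is the stratum of $Q$ in $\hM(W_L)$.
By homogeneity, $F$ acts on $\Sigma'$ through a finite group. The small balls
$U$ of $Z^F$ centred at $\hat p$ are cones, so they are contractible. The set
$U\cap\Sigma$ is homotopy equivalent to $L^F\times(\Sigma')^F$, which is
contractible by induction. These balls form a basis of the topology of $Z^F$. A
map which is a weak homotopy equivalence over each member of a basis is a weak
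homotopy equivalence \cite[Theorem 6]{mccord}. So the manifold $\Sigma^F$ is
weakly equivalent to $Z^F$, and it is contractible.
\end{proof}

Taking $F=1$, we see that $\Sigma(Q)$ is the universal cover of $L^\circ$, where
$L$ is the flat of $Q$. Taking $Q=1$, we recover that $\bB$ is torsion-free,
since it acts freely on $\tM$.

The projection $\M\to\M(W_L)$ lifts to the universal covers. The lift is
equivariant for a morphism
$$\rho:N_\Gamma(Q)\longrightarrow\Gamma(W_L),$$
which maps $Q$ isomorphically onto $\bP(W_L)$. The group $\bP$ is transitive on
the fibres of $\hM\to V$, and an element which maps one point of $\Sigma(Q)$ to
another normalizes $Q$. So $N_\bP(Q)/Q$ is the deck group of
$\Sigma(Q)\to L^\circ$. Together with $\rho$, this gives an isomorphism
\begin{equation}\label{split}
N_\bP(Q)\stackrel\sim\longrightarrow\pi_1(L^\circ)\times\bP(W_L).
\end{equation}

\section{Proof of the theorem}

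We first treat the subgroups of $\bP$. We consider spaces of the form
$$T=\Sigma_1\times\dots\times\Sigma_r\times\Xi_\CM.$$
Here $\Sigma_j$ is a stratum of $\hM(W_j)$, with flat $L_j\neq0$, for an
irreducible parabolic subgroup $W_j$ of $W$, and $\Xi_\CM$ is the
complexification of a real affine space $\Xi$. An automorphism of $T$ is
{\em admissible} if it acts on $\Xi_\CM$ by an affine automorphism of $\Xi$, and
permutes the $\Sigma_j$ by lifts of unitary isomorphisms between the groups
$W_j$. The rotations of the $\Sigma_j$ and the translations of $\Xi$ form a real
vector space $\gt$ of admissible automorphisms. It is normalized by all
admissible automorphisms.

\begin{prop}\label{pure}
Let $K$ be a subgroup of $\bP$. There is a space $T(K)$ as above, of dimension
at most $n$, and an action of $N_\Gamma(K)$ on it by admissible automorphisms,
such that:
\begin{itemize}
\item[(i)] the action identifies $C_\bP(K)$ with
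$\prod\pi_1(L_j^\circ)\times\Lambda$, where $\Lambda$ is a lattice of
translations of $\Xi$;
\item[(ii)] $K$ acts by elements of $\gt$.
\end{itemize}
For $K=1$ we have $T(K)=\tM$, with the natural action.
\end{prop}

\begin{proof}
We construct $T(K)$ by induction on the rank; in rank $0$ it is a point. The
construction involves no choice, so it is functorial for isomorphisms of triples
$(W,\tM,K)$. This gives the action of $N_\Gamma(K)$.

If $W=\prod W_i$ is reducible, let $K_i$ be the projection of $K$ to
$\bP(W_i)$. The centralizer of $K$ is the product of the centralizers of the
$K_i$, and we take $T(K)=\prod T(K_i)$. Now let $W$ be irreducible, and put
$C=C_\bP(K)$.

\smallskip
{\em First case: $K$ has no hyperbolic element.} Let $Q$ be the smallest
parabolic subgroup containing $g'$ for all $g\in K$, and let $L$ be its flat. By
lemma \ref{ell}, $Q$ is proper. It is normalized by $N_\Gamma(K)$, and in
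particular by $K$ and $C$. We take
$$T(K)=\Sigma(Q)\times T(\rho(K)),$$
where the second factor is given by induction for $W_L$. The group $K$ acts on
$\Sigma(Q)$ by powers of $\bpi$. This gives (ii). As these powers are central,
(\ref{split}) identifies $C$ with
$\pi_1(L^\circ)\times C_{\bP(W_L)}(\rho(K))$, which gives (i). If $K=1$, then
$Q=1$ and $T(K)=\tM$.

\smallskip
{\em Second case: $K$ has a hyperbolic element.} Let $\Omega\subset\cH$ be the
union of the axes of the hyperbolic elements of $K$. Let $Q$ be the pointwise
stabilizer in $\bP$ of the preimage of $\Omega$ in $\hM$. By proposition
\ref{inter} it is a proper parabolic subgroup, and it is normalized by
$N_\Gamma(K)$. Its flat $L$ has dimension at least $2$, because an axis is not
discrete and lies above $L$.

The function $f=\prod_{H\not\supset L}\alpha_H$ is multiplied by constants under
$N_\Gamma(K)$. So this group acts by translations on the real affine line
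$\Xi_0$ of level sets of $\arg f:\tM\to\RM$. On $\Xi_0$ the group $Q$ acts
trivially, since $f$ does not vanish on $L^\circ$, while $\bpi$ acts
non-trivially.

An element $g\in C$ preserves each axis in $\Omega$, with its orientation. If
$g$ is not hyperbolic, it fixes $\Omega$ pointwise, and then $g'\in Q$. So the
non-hyperbolic elements of $C$ form the group
$(C\cap Q)\times\langle\bpi\rangle$. There are two possibilities.
\begin{itemize}
\item If $C$ has no hyperbolic element, we put $\Xi_1=\Xi_0$.
\item If $C$ has a hyperbolic element, then $\Omega$ is the axis of this
element, and we put $\Xi_1=\Xi_0\times\Omega$. Both $K$ and $C$ act on $\Omega$
by translations. Those of $C$ form an infinite cyclic group, by lemma \ref{dyn}.
\end{itemize}
In both cases $N_\Gamma(K)$ acts affinely on $\Xi_1$, and $K$ acts by
translations. The group $C$ acts through a lattice $\Lambda_1$, with kernel
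$C\cap Q$. As $K$ normalizes $Q$, the morphism $\rho$ maps $C\cap Q$
isomorphically onto $C_{\bP(W_L)}(\rho(K))$. Hence the map
$$C\longrightarrow\Lambda_1\times C_{\bP(W_L)}(\rho(K))$$
is bijective, and we take $T(K)=(\Xi_1)_\CM\times T(\rho(K))$.

\smallskip
In each case the new factor has dimension at most $\dim L$, and $W_L$ has rank
$n-\dim L$. This gives the bound on the dimension.
\end{proof}

We can now prove theorem \ref{main}. Let $T=T(K)$ and $C=C_\bB(K)$. The subgroup
$C_\bP(K)$ has finite index in $C$. It acts freely and properly on $T$, with
quotient
$$\M_K=L_1^\circ\times\dots\times L_r^\circ\times\Xi_\CM/\Lambda,$$
where the last factor is an algebraic torus. The stabilizers of points of $T$ in
$C$ are thus finite, and they are trivial because $\bB$ is torsion-free. So
$X_K=T/C$ is the quotient of $\M_K$ by a free action of $W_K$, and its
fundamental group is $C$.

The group $G$ normalizes $K$, so it acts on $T$. We correct this action so that
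it factors through $F$. Let $\gt'\subset\gt$ be the subspace of elements which
commute with $C$. It is normalized by $G$, and $K$ acts on $T$ through $\gt'$ by
proposition \ref{pure} (ii). Push the extension $1\to K\to G\to F\to1$ forward
along $K\to\gt'$. We get an extension of $F$ by $\gt'$ which acts on $T$. It
splits, because $F$ is finite and $\gt'$ is a real vector space. So $F$ acts on
$T$ by admissible automorphisms, and the class of $g\in G$ acts as $g$ followed
by an element of $\gt'$. In particular $F$ normalizes $C$ and acts on it as $G$
does, so that $C^F=C_\bB(G)$. When $K=1$ we keep the given action of $F=G$,
which proves (iii).

Let $j$ run over representatives of the orbits of $F$ on $\{1,\dots,r\}$, and
let $F_j$ be the stabilizer of $j$. Then
$$T^F\simeq\prod_j\Sigma_j^{F_j}\times(\Xi^F)_\CM.$$
This space is contractible, by proposition \ref{strata}. Let $x\in X_K$ be the
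image of one of its points. By uniqueness of path lifting, $T^F$ is a covering
of the component of $x$ in $X_K^F$. Suppose that $c\in C$ maps a point
$y\in T^F$ into $T^F$. For $\varphi\in F$, the element
$c^{-1}\varphi c\varphi^{-1}$ of $C$ fixes $y$, so it is trivial. Thus
$c\in C^F$. Conversely, $C^F$ preserves $T^F$. So the component of $x$ is
$X_G=T^F/C^F$, and the inclusion identifies its fundamental group with $C^F$.
Admissible automorphisms which normalize $C_\bP(K)$ act on $\M_K$ by linear maps
of $\prod L_j$ and monomial maps of the torus, so the action of $F$ is
algebraic. This proves (ii).

By the same argument, $\M_G=T^F/C_\bP(G)$ is a component of $\M_K^F$, namely
$$\M_G\simeq\prod_j(L_j^\circ)^{F_j}\times(\Xi^F)_\CM/\Lambda^F.$$
The first factors are Springer spaces. The last one is a torus, since
$\Lambda^F$ is a lattice of translations of $\Xi^F$. The variety $\M_G$ is
aspherical, with universal cover $T^F$. The group $W_G=C_\bB(G)/C_\bP(G)$ acts
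freely on it, by linear and monomial maps, with quotient $X_G$. This proves (i).
\qed

\begin{rem}
Let $W$ be irreducible and let $G=\langle b\rangle\subset\bB$. If $b$ is
periodic, then $K\subset\langle\bpi\rangle$ and $T=\tM$, and $\M_G$ is the
regular part of an eigenspace, as in \cite{bdm}. At the other extreme, suppose
that $b$ is not periodic and normalizes no parabolic subgroup other than $1$ and
$\bP$. Then $Q=1$ in the proof of proposition \ref{pure}, and we are in the
second case. So $T=\CM^2$, and $C_\bB(b)\simeq\ZM^2$ acts on it by translations.
For the symmetric groups this is the pseudo-Anosov case of \cite{gmw}.
\end{rem}

\end{document}
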